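# Chvátal's toughness conjecture for χ-bounded classes, with sharp results for $(P_4\cup kP_1)$-free graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shan proved that 23-tough $(P_4\cup P_1)$-free graphs are Hamiltonian, and Chen recently lowered 23 to the optimal value 1. We go further in three directions. First, Chvátal's toughness conjecture holds in every χ-bounded class. In particular it holds for perfect graphs, and for $L$-free graphs for every linear forest $L$. Second, we characterize the $(P_4\cup P_1)$-free graphs in which every linear forest with at most $h$ edges extends to a Hamilton cycle. Third, toughness 1 suffices for $(P_4\cup kP_1)$-free graphs of large connectivity, for every $k$.

## 1. Introduction

Graphs are finite and simple unless stated otherwise. Write $c(G)$ for the number of components of $G$. A *cutset* is a set $S\subseteq V(G)$ with $c(G-S)\ge2$. The graph is *$t$-tough* if $|S|\ge t\,c(G-S)$ for every cutset $S$, and *$L$-free* if it has no induced copy of $L$. A *linear forest* is a disjoint union of paths. All statements about Hamiltonicity concern graphs with at least three vertices.

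Chvátal [4] conjectured that, for some constant $t_0$, every $t_0$-tough graph is Hamiltonian. The conjecture is open.

### Previous results

Jung [10] proved that 1-tough $P_4$-free graphs are Hamiltonian. For $(P_4\cup P_1)$-free graphs, Shan [16] proved that toughness 23 suffices, and Lu, Wu and Zhou [12] lowered this to 7. Chen [1] then obtained the optimal value 1, confirming a conjecture of Nikoghosyan. (I know Chen's result only as quoted in [2, 3], and do not use it.)

Toughness 2 suffices for chordal graphs [2], and toughness $3/2$ suffices for $2P_2$-free graphs [3]. After the work of Shan and Tanyel [17], the conjecture was known for $L$-free graphs for every five-vertex linear forest $L$ except $P_5$.

Every 1-tough $2k$-connected $(P_2\cup kP_1)$-free graph is Hamiltonian [13, 19]. Liu and Tian [11] treat $(P_3\cup kP_1)$-free graphs under the same hypotheses.

### New results

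Let $\alpha$ and $\omega$ denote the independence and clique numbers, and define
$$
\rho(G)=\max\left\{\frac{|U|}{\alpha(G[U])}:\ \emptyset\ne U\subseteq V(G),\ \omega(G[U])\le 33\right\}.
$$

**Theorem 1.** *If $G$ is $17\rho(G)$-tough, then $G$ is Hamiltonian.*

**Corollary 2.**

1. *Let $\mathcal G$ be a class closed under induced subgraphs, in which $\chi\le f(\omega)$ for a nondecreasing function $f$. Then every $17f(33)$-tough graph in $\mathcal G$ is Hamiltonian.*
2. *Every $561$-tough perfect graph is Hamiltonian.*
3. *For $\ell\ge2$, every $17(\ell-1)^{32}$-tough $P_\ell$-free graph is Hamiltonian. Hence Chvátal's conjecture holds for $L$-free graphs, for every linear forest $L$.*
4. *For every $s\ge 3$, all $K_{1,s}$-free graphs of sufficiently large connectivity are Hamiltonian.*

*Proof.* Since $|U|/\alpha(G[U])\le\chi(G[U])$, parts 1 and 2 follow from Theorem 1.

Gyárfás [6] proved that $\chi\le(\ell-1)^{\omega-1}$ for $P_\ell$-free graphs, and every linear forest is an induced subgraph of a path. This gives part 3.

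By Ramsey's theorem, $K_{1,s}$-free graphs with $\omega\le33$ have bounded degree, so $\rho$ is bounded on $K_{1,s}$-free graphs. If such a graph is $\kappa$-connected and $S$ is a cutset, then each component of $G-S$ has at least $\kappa$ neighbours in $S$. Each vertex of $S$ has neighbours in at most $s-1$ components. So the graph is $\kappa/(s-1)$-tough, which gives part 4. ∎

To my knowledge, the conjecture was previously open already for $P_5$-free graphs and for perfect graphs. The constants above are not optimized. The next two theorems have optimal toughness conditions.

For a set $F$ of pairs of vertices, $G+F$ denotes $G$ with the missing pairs of $F$ added as edges.

**Theorem 3.** *Let $h\ge0$, and let $G$ be a $(P_4\cup P_1)$-free graph with at least $h+3$ vertices. The following are equivalent.*

* *(a) $c(G-S)\le|S|-h$ for every cutset $S$.*
* *(b) For every set $F$ of at most $h$ pairs of vertices that forms a linear forest, $G+F$ has a Hamilton cycle containing $F$.*

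The case $h=0$ is Chen's theorem, and the new content is $h\ge1$. The case $h=1$ shows that **every $(P_4\cup P_1)$-free graph of toughness greater than 1 is Hamiltonian-connected**. Under Shan's original hypothesis of 23-toughness, one may prescribe any linear forest with at most 44 edges.

**Theorem 4.** *For every $k\ge1$, every 1-tough, $8(k+3)^2$-connected, $(P_4\cup kP_1)$-free graph is Hamiltonian.*

Theorem 4 covers every linear forest for which such a statement can hold. Indeed, a linear forest that is not an induced subgraph of any $P_4\cup kP_1$ contains an induced $2P_2$. Following Chvátal [4], attach a pendant vertex to each vertex of $K_{2\ell+1}$, and then add $\ell$ universal vertices. This graph is $2P_2$-free, $\ell$-connected and 1-tough. It is not Hamiltonian, because each of the $2\ell+1$ pendant vertices would need a cycle edge to a universal vertex. The case $\ell=1$ also shows that the connectivity hypothesis cannot be dropped when $k\ge2$.

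## 2. Proof of Theorem 1

We contract a maximal family of disjoint 34-cliques and find two edge-disjoint spanning trees in the contracted graph. Together the trees will use each clique vertex at most once and every other vertex at most three times. A spanning Eulerian subgraph of their union then lifts to a Hamilton cycle.

### 2.1 Notation and standard tools

Let $V=V(G)$, let $\mathcal Q$ be a family of disjoint cliques, and put $R=V\setminus\bigcup\mathcal Q$. The *nodes* are the cliques in $\mathcal Q$ and the vertices in $R$. Let $\mathcal N$ be the set of nodes.

By contracting the cliques, we view any multiset $E$ of edges of $G$ as a multigraph on $\mathcal N$. Edges remember their ends in $G$, and *matching* always means a matching of $G$. Sums of edge sets are multiset sums.

For $X\subseteq\mathcal N$, let $i_E(X)$ count the edges of $E$ *inside* $X$, that is, with both ends in nodes of $X$. For a partition $\mathcal P$ of $\mathcal N$, let $e_E(\mathcal P)$ count the edges of $E$ joining different parts.

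Call $E$ *$m$-sparse* if $i_E(X)\le m(|X|-1)$ for all nonempty $X\subseteq\mathcal N$. Call it *$m$-spanning* if it contains $m$ edge-disjoint spanning trees on $\mathcal N$. We use Hall's theorem and the following two classical results; see [14].

**Tree packing (Tutte, Nash-Williams, Edmonds).** The $m$-sparse edge sets of a multigraph on $\mathcal N$ are exactly the unions of $m$ forests. They are the independent sets of a matroid with rank function
$$
r_m(E)=\min_{\mathcal P}\bigl(m(|\mathcal N|-|\mathcal P|)+e_E(\mathcal P)\bigr).\tag{1}
$$
Thus $E$ is $m$-spanning if and only if $r_m(E)=m(|\mathcal N|-1)$. Equivalently, $e_E(\mathcal P)\ge m(|\mathcal P|-1)$ for all $\mathcal P$.

**Rado's theorem.** A finite family of subsets of a matroid has an independent system of distinct representatives if the union of any $j$ members has rank at least $j$, for every $j$.

For an $m$-sparse $E$, call a nonempty set $X\subseteq\mathcal N$ *tight* if $i_E(X)=m(|X|-1)$. We need three elementary facts.

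**(T1)** *If tight sets $X,Y$ intersect, then $X\cap Y$ and $X\cup Y$ are tight, and every edge inside $X\cup Y$ is inside $X$ or inside $Y$.*

Indeed, sparsity forces equality in $i_E(X)+i_E(Y)\le i_E(X\cap Y)+i_E(X\cup Y)$. Since singletons are tight, the maximal tight sets partition $\mathcal N$.

**(T2)** *If $E+e$ is not $m$-sparse, there is a smallest tight set $Y_0$ containing the ends of $e$. For every $f\in E$ inside $Y_0$, the set $E+e-f$ is $m$-sparse.*

The sets that violate sparsity in $E+e$ are exactly the tight sets containing the ends of $e$, and each violates it by one. Their intersection $Y_0$ is tight by (T1).

**(T3)** *If $X$ is tight, then replacing the edges inside $X$ by any $m$-sparse set of edges inside $X$ preserves sparsity.*

If $Y$ meets $X$, at most $i_E(X\cup Y)-i_E(X)\le m|Y\setminus X|$ edges are inside $Y$ but not inside $X$. After the replacement, at most $m(|X\cap Y|-1)$ edges are inside both.

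### 2.2 Completing to spanning trees with a matching

An *$m$-support* is a multiset $A$ of oriented edges of $G$, with no directed cycle, such that every vertex of $R$ has outdegree $m$ and every other vertex has outdegree $0$.

Every $m$-support is $m$-sparse. This is because each nonempty $X\subseteq\mathcal N$ contains a node that is the tail of no edge inside $X$. Take a clique if $X$ contains one, and a sink otherwise.

For $U\subseteq V$, let $\lambda(U)$ be the number of components of the multigraph $(\mathcal N,E(G[U]))$ that contain a member of $\mathcal Q$.

The next lemma adapts the exchange method of Win [18] and Ellingham–Zha [5], which Hasanvand [8] extended to several trees. Its useful feature is that the hypothesis counts only components containing a clique and does not depend on the support.

**Lemma 5.** *Suppose $Z\subseteq V$ satisfies*
$$
\lambda(Z\setminus S)\le1+\frac{|S|}{2m}\qquad\text{for all }S\subseteq Z.
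$$
*Then, for every $m$-support $A$, there is a matching $M$ of $G[Z]$ such that $A+M$ is $m$-spanning.*

*Proof.* Call a matching $M$ of $G[Z]$ *feasible* if $A+M$ is $m$-sparse. The empty matching is feasible. Fix a largest feasible matching $M$.

For $S\subseteq V(M)$, let $M_S$ consist of the edges of $M$ with no end in $S$. The *$S$-blocks* are the maximal tight sets of $A+M_S$. Since $A+M$ is sparse, each $S$-block is also tight for $A+M$, and no edge of $M\setminus M_S$ is inside an $S$-block.

Call $S$ *good* if, for every $v\in Z\setminus S$, there is a feasible matching $M^v$ such that

* $|M^v|=|M|$ and $M^v$ does not cover $v$;
* every edge of $M\triangle M^v$ avoids $S$ and is inside the $S$-block containing $v$.

The set $V(M)$ is good, with $M^v=M$. Let $S$ be a minimal good set.

**Claim.** *Every edge of $G[Z\setminus S]$ is inside an $S$-block.*

Suppose that such an edge $uv$ joins different blocks $X_u$ and $X_v$. Apply to $M$ both the change that produces $M^u$ and the change that produces $M^v$. These changes take place in disjoint blocks, so the result is a matching $M^*$ of size $|M|$ covering neither $u$ nor $v$. By (T3), $M^*$ is feasible. The sets $X_u,X_v$ are tight for $A+M^*$.

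The larger matching $M^*+uv$ is not feasible. Let $Y_0$ be the smallest tight set of $A+M^*$ containing $u$ and $v$, and put $Y=Y_0\cup X_u\cup X_v$. By (T1), $Y$ is tight for $A+M^*$. All changes took place inside $Y$, so $Y$ is also tight for $A+M$.

Let $T$ consist of the vertices of $S$ whose $M$-edge is inside $Y$, and put $S'=S\setminus T$. Every edge of $M$ inside $Y$ avoids $S'$. Hence $Y$ is tight for $A+M_{S'}$ and lies in an $S'$-block. Since $Y$ lies in no $S$-block, $T\ne\emptyset$.

We show that $S'$ is good. Every $S$-block lies in an $S'$-block, so the old matchings $M^w$ still work for $w\in Z\setminus S$.

Now let $w\in T$, and let $f$ be its $M$-edge. Since $f$ meets $S$, it belongs to $M^*$ and is inside neither $X_u$ nor $X_v$. By (T1), it is inside $Y_0$. By (T2), the matching $M^*+uv-f$ is feasible. It has size $|M|$, does not cover $w$, and differs from $M$ only in edges inside $Y$ that avoid $S'$.

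Thus $S'$ is good, contradicting the minimality of $S$. This proves the claim.

Let there be $b$ $S$-blocks, of which $b'$ contain a member of $\mathcal Q$. The claim gives
$$
b'\le\lambda(Z\setminus S)\le1+\frac{|S|}{2m}.
$$
We count three disjoint sets of edges in $A+M$.

* Exactly $m(|\mathcal N|-b)$ edges are inside blocks.
* By acyclicity, each of the $b-b'$ blocks without a clique has a vertex whose $m$ outgoing $A$-edges all leave the block.
* At least $|S|/2$ edges of $M$ meet $S$, and none of these is inside a block.

Therefore
$$
|A+M|\ge m(|\mathcal N|-b')+|S|/2\ge m(|\mathcal N|-1).
$$
As $A+M$ is $m$-sparse, it is $m$-spanning. ∎

### 2.3 Constructing the Hamilton cycle

Put $\rho=\rho(G)$ and $t=17\rho$, and let $G$ be $t$-tough. We may assume that $G$ is not complete. Let $\mathcal Q$ be a maximal family of disjoint 34-vertex cliques, so that $\omega(G[R])\le33$.

**Step 1: private neighbours for the vertices of $R$.**

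Every nonempty independent set $I$ satisfies $|N(I)|\ge t|I|$. For $|I|\ge2$, apply toughness to the cutset $N(I)$. For $|I|=1$, use that a noncomplete $t$-tough graph has connectivity, and hence minimum degree, at least $2t$.

Every nonempty $U\subseteq R$ contains an independent set of size at least $|U|/\rho$. Hence at least $17|U|$ vertices have a neighbour in $U$. By Hall's theorem, we can assign 17 neighbours to each $v\in R$ so that no vertex is assigned twice.

Draw an arc from $v$ to each vertex assigned to it. All indegrees are at most one, so the directed cycles are vertex-disjoint. Deleting one arc from each directed cycle costs each vertex at most one outgoing arc. We can therefore choose pairwise disjoint sets
$$
L(v)\subseteq N(v),\qquad |L(v)|=16\qquad(v\in R)
$$
such that the arcs from $v$ to $L(v)$, over all $v\in R$, form an acyclic digraph on $V$.

This digraph has a sink, which cannot lie in $R$. Thus $\mathcal Q\ne\emptyset$. In particular $G$ contains $K_{33}$, so $\rho\ge33$ and $t\ge561$.

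Split each $L(v)$ into two sets $L_1(v),L_2(v)$ of size 8. Let $A$ be the 8-support consisting of the arcs from each $v\in R$ to $L_1(v)$.

**Step 2: an auxiliary matching.**

Let $S\subseteq V$. A component counted by $\lambda(V\setminus S)$ either is a single clique contained in $S$, or contains a component of $G-S$. Hence
$$
\lambda(V\setminus S)\le\frac{|S|}{34}+1+\frac{|S|}{561}\le1+\frac{|S|}{32}.
$$
Apply Lemma 5 with $m=16$, $Z=V$ and the support $A+A$. We obtain a matching $M$ such that
$$
2e_A(\mathcal P)+e_M(\mathcal P)\ge16(|\mathcal P|-1)
$$
for every partition $\mathcal P$. For every $D\subseteq M$, it follows that
$$
e_{A+(M\setminus D)}(\mathcal P)\ge e_A(\mathcal P)+\tfrac12\bigl(e_M(\mathcal P)-|D|\bigr)\ge8(|\mathcal P|-1)-\tfrac12|D|.
$$
By (1),
$$
r_8\bigl(A+(M\setminus D)\bigr)\ge8(|\mathcal N|-1)-\tfrac12|D|.\tag{2}
$$
Taking $D=\emptyset$ shows that $A+M$ is 8-spanning.

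**Step 3: reserving two neighbours of each vertex of $R$.**

Consider the dual of the 8-sparse matroid on $A+M$. A set $D\subseteq M$ is independent in the dual exactly when $A+(M\setminus D)$ is 8-spanning. By (2), every $D\subseteq M$ has dual rank
$$
|D|+r_8\bigl(A+(M\setminus D)\bigr)-r_8(A+M)\ge|D|/2.
$$

Restrict the dual to $M$, replace each edge by its two ends as parallel elements, and add each vertex not covered by $M$ as a coloop. This gives a matroid on $V$ in which every set $U$ has rank at least $|U|/4$.

List each set $L_2(v)$ twice. The union of any $j$ members of this list has at least $4j$ vertices, and so has rank at least $j$. Rado's theorem gives a set $W$, independent in this matroid, that consists of two vertices from each $L_2(v)$.

Let $M'$ be obtained from $M$ by deleting the edges that meet $W$. Then $A+M'$ is 8-spanning. No edge of $M'$ meets $W$, and no arc of $A$ has its head in $W$.

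Put $Z=V\setminus W$. We claim that
$$
\lambda(Z\setminus S)\le1+|S|/4\qquad\text{for all }S\subseteq Z.\tag{3}
$$
Let $\mathcal P$ be the partition into components of $(\mathcal N,E(G[Z\setminus S]))$, and put $p=|R\cap(W\cup S)|$. These $p$ vertices are isolated nodes, so $|\mathcal P|\ge\lambda(Z\setminus S)+p$.

An edge of $A+M'$ joining different parts must meet $W\cup S$. Among such edges, at most $8p$ are arcs of $A$ with tail in $W\cup S$, at most $|S|$ are arcs of $A$ with head in $S$, and at most $|S|$ belong to $M'$. Since $A+M'$ is 8-spanning,
$$
8\bigl(\lambda(Z\setminus S)+p-1\bigr)\le8p+2|S|.
$$
This is (3).

**Step 4: the cycle.**

Let $A^*$ be the 2-support consisting of the arcs from each $v\in R$ to $W\cap L_2(v)$. By (3) and Lemma 5, there is a matching $M^*$ of $G-W$ such that $A^*+M^*$ contains edge-disjoint spanning trees $T_1,T_2$ on $\mathcal N$.

A vertex of $W$ is the head of one arc of $A^*$ and is not covered by $M^*$. Any other vertex is the head of no arc of $A^*$. Hence, in $A^*+M^*$, vertices of $R$ have degree at most 3, and all other vertices of $G$ have degree at most 1.

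We now use Jaeger's parity argument [9]. Pair up the odd-degree nodes of $T_1$, and add to $T_1$ the symmetric difference of the $T_2$-paths joining the pairs. The result is a connected spanning multigraph on $\mathcal N$ with all degrees even. Since $G$ is not complete, $|\mathcal N|\ge2$, so all these degrees are positive. Every vertex of $R$ therefore has degree exactly 2.

Take an Euler tour of this multigraph. It visits each vertex of $R$ once and each clique $Q\in\mathcal Q$ at least once. The vertices at which it enters and leaves $Q$, over all visits, are pairwise distinct.

At one visit to $Q$, join the entry vertex to the exit vertex by a path through all vertices of $Q$ that are never entry or exit vertices. At every other visit, join them by an edge. Doing this for every $Q$ gives a Hamilton cycle of $G$. ∎

## 3. Proof of Theorem 3

We use Seinsche's theorem [15]: the complement of a connected $P_4$-free graph with at least two vertices is disconnected. The vertex sets of the components of the complement are called *co-components*. Vertices in different co-components are adjacent, so every independent set lies in one co-component.

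We also use Pósa's rotations. Suppose a path starts at $y$, and $v$ is a neighbour of $y$ whose predecessor on the path is $w$. *Rotating at $v$* replaces $wv$ by $yv$. This reverses the segment from $y$ to $w$ and gives a path starting at $w$. If $w=y$, nothing changes.

### 3.1 Safe sets

In this subsection $G$ is any graph, and $F$ is a set of pairs forming a linear forest. Let $C$ be a longest cycle of $G+F$ containing $F$, and suppose that $C$ is not Hamiltonian. Orient $C$, and write $v^-,v^+$ for the predecessor and successor of $v$ on $C$. The edges of $C$ outside $F$ are called *free*; they are edges of $G$.

Let $H$ be a component of $G-V(C)$, and let $X\subseteq V(C)$ be its set of neighbours. For $X\subseteq S\subseteq V(C)$, call a path $P$ of $G+F$ *$S$-faithful* if

* $V(C)\subseteq V(P)\subseteq V(G)\setminus V(H)$ and $F\subseteq E(P)$;
* every edge of $P$ with an end in $S$ is an edge of $C$.

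Call such a set $S$ *safe* if no $S$-faithful path has both ends in $S$. The set $X$ is safe, since an $X$-faithful path with both ends in $X$ closes through $H$ to a longer cycle containing $F$. We will enlarge safe sets, in the spirit of Woodall's hopping lemma.

Let $S$ be safe. A *start* is a vertex $a\in V(C)\setminus S$ such that $a^-\in S$ and $a^-a$ is free. A *finish* is a vertex $b\in V(C)\setminus S$ such that $b^+\in S$ and $bb^+$ is free.

**(S1)** *No free edge has both ends in $S$.*

Otherwise, deleting that edge from $C$ contradicts safety.

**(S2)** *Two distinct starts are nonadjacent and have no common neighbour outside $C$. The same holds for finishes.*

Otherwise, for starts $a,a'$, delete $a^-a$ and $a'^-a'$ from $C$. Then join $a$ to $a'$, either directly or through the common neighbour. That neighbour is not in $H$, because $a\notin X$. We obtain an $S$-faithful path with both ends in $S$. The argument for finishes is symmetric.

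**Lemma 6.** *Suppose $c(G-T)\le|T|-|F|$ for every cutset $T$. If $S$ is safe, then $G-S-V(H)$ contains an induced $P_4$.*

*Proof.* Suppose not. Enlarging $S$ preserves $P_4$-freeness, so we may assume that $S$ is a maximal safe set.

The cycle $C$ has a free edge, so $S\ne V(C)$ by (S1). Thus $S$ is a cutset, and $G-S$ has at most $|S|-|F|-1$ components other than $H$.

For each such component $D$, let $g(D)$ count the free edges between $D$ and $S$. Let $f_1(D)$ and $f_2(D)$ count the edges of $F$ with exactly one and exactly two ends in $D$, respectively. By (S1),
$$
\sum_D\bigl(g(D)-f_1(D)-2f_2(D)\bigr)=2|S|-\sum_{v\in S}d_F(v)-\sum_{v\notin S}d_F(v)=2(|S|-|F|).
$$
So some summand exceeds 2. Each summand is even, because $g(D)+f_1(D)$ counts the edges of $C$ with exactly one end in $D$. Fix $D$ such that, omitting $D$ from the notation,
$$
g\ge f_1+2f_2+4.\tag{4}
$$

There are $(g+f_1)/2$ maximal subpaths of $C$ with all vertices in $D$. At most $f_1+f_2$ of them contain an end of an edge of $F$. By (4), at least two contain no such end. Call them $Q_1,Q_2$, with $Q_i$ running from the start $a_i$ to the finish $b_i$.

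By (S2), the starts in $D$ lie in one co-component $A$ of $D$, and the finishes in $D$ lie in one co-component $A'$.

Suppose $A\ne A'$. Then $Q_2$ has an edge $zz'$ with $z\in A$ and $z'\notin A$. This edge is free, and $zb_1,z'a_1\in E(G)$. Remove $Q_1$ from $C$ and insert it between $z$ and $z'$. The result is an $S$-faithful path with ends $a_1^-,b_1^+\in S$, a contradiction.

Hence $A=A'$. The set $B=V(D)\setminus A$ is nonempty by Seinsche's theorem. Its vertices are adjacent to both $a_1$ and $a_2$, so $B\subseteq V(C)$ by (S2).

By maximality, $S\cup B$ is not safe. So there is an $S$-faithful path with both ends in $S\cup B$. Choose one, $P$, with as many ends in $S$ as possible. Since $S$ is safe, $P$ has an end $y\in B$. Traverse $P$ from $y$.

At most one end of $P$ lies in $S$, so $P$ contains all but at most one of the edges of $C$ that meet $S$. Hence at least $g-1+f_1\ge2f_1+3$ edges of $P$ have exactly one end in $D$. These edges alternately leave and enter $D$, so at least $f_1+1$ of them enter $D$.

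Some entering edge $sa$, with $a\in V(D)$, is therefore not in $F$. It is an edge of $G$, so $s\in S$, and it is a free edge of $C$. Thus $a$ is a start or a finish. It follows that $a\in A$ and $ya\in E(G)$. Rotating at $a$ gives an $S$-faithful path in which the end $y$ is replaced by $s$. This contradicts the choice of $P$. ∎

### 3.2 Completing the proof

**(a) implies (b).** By (a), $G$ is $(h+2)$-connected. We first find some cycle through $F$. This is immediate if $F=\emptyset$.

Otherwise, let $F$ consist of $p$ nontrivial paths. Delete their $|F|-p$ internal vertices from $G$, and join the two ends of each path by an edge. The resulting graph is $(p+2)$-connected. Häggkvist and Thomassen [7] proved that any $p$ independent edges of a $(p+1)$-connected graph lie on a cycle. Restoring the paths gives a cycle of $G+F$ containing $F$.

Suppose a longest such cycle is not Hamiltonian, and define $H$ and $X$ as in Section 3.1. Since $X$ is safe, Lemma 6 gives an induced $P_4$ in $G-X-V(H)$. Together with any vertex of $H$, it induces $P_4\cup P_1$, a contradiction.

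**(b) implies (a).** Taking $F=\emptyset$ shows that $G$ is connected. Given a cutset $S$, let $F$ be a path on vertices of $S$ with $\min\{h,|S|-1\}$ edges. A Hamilton cycle through $F$ shows that
$$
c(G-S)\le|S|-|F|=\max\{|S|-h,\,1\}.
$$
Since $c(G-S)\ge2$, (a) follows. ∎

## 4. Proof of Theorem 4

Suppose that $G$ satisfies the hypotheses and is not Hamiltonian. We use the notation of Section 3.1 with $F=\emptyset$. Put $q=2k+2$, so that $G$ is $2(q+4)^2$-connected.

By (S1), $X$ is a cutset. By (S2), $I=\{x^+:x\in X\}$ is independent, and $|I|=|X|\ge2(q+4)^2$. For $a\in I$, write $x_a=a^-\in X$. Define
$$
Y=\{y\notin X:\ |N(y)\cap I|\ge3\},\qquad G_0=G-X-Y.
$$
By (S2), $Y\subseteq V(C)\setminus I$.

The graph $G_0$ is $P_4$-free. Indeed, at most eight vertices of $I$ lie on or have a neighbour on a given induced $P_4$ of $G_0$, and $k$ other vertices of $I$ would complete an induced $P_4\cup kP_1$.

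Each component of $G_0$ contains at most two vertices of $I$. Three such vertices would lie in one co-component, and a vertex of another co-component would then belong to $Y$.

By Lemma 6, $X\cup Y$ is not safe. So there are $X$-faithful paths with both ends in $X\cup Y$. Choose one, $P_0$, with as many ends in $X$ as possible. Since $X$ is safe, we can direct $P_0$ to start in $Y$.

Let $\mathcal F$ be the family of $X$-faithful paths that start in $Y$, have the same last vertex as $P_0$, and have the same edges meeting $X$ as $P_0$. Define
$$
I_0=\{a\in I:ax_a\in E(P_0)\},\qquad J(y)=N(y)\cap I_0\quad(y\in Y).
$$
At most one end of $P_0$ lies in $X$. Hence $|I_0|\ge|I|-1$, and $|J(y)|\ge2$ for all $y\in Y$.

Call $y\in Y$ *pure* if it is complete to (adjacent to every vertex of) each component of $G_0$ in which it has a neighbour. Say that two sets *cross* if they intersect and neither contains the other. We establish four facts.

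**(i)** *If $y\in Y$ is not pure, then all but at most $q$ vertices of $I$ lie in components of $G_0$ to which $y$ is complete.*

Some component $D$ has an edge $ww'$ such that $y$ is adjacent to $w$ but not to $w'$. Also $y$ has a neighbour $a\in I\setminus V(D)$. The path $w'wya$ is induced. So $y$ has non-neighbours in at most $k-1$ components other than $D$ and the component of $a$. Altogether, these at most $k+1$ components contain at most $q$ vertices of $I$.

**(ii)** *If $J(y)$ and $J(z)$ cross, then $|I_0\setminus(J(y)\cup J(z))|\le q$.*

Choose $a\in J(y)\setminus J(z)$, $a'\in J(z)\setminus J(y)$ and $b\in J(y)\cap J(z)$. If $yz$ is an edge, then $ayza'$ is an induced path. Otherwise $aybz$ is an induced path. In both cases, $k$ vertices of $I_0\setminus(J(y)\cup J(z))$ would complete an induced $P_4\cup kP_1$.

**(iii)** *Let $P\in\mathcal F$ start at $y$, and let $a\in I_0$ lie in a component of $G_0$ to which $y$ is complete. Let $z$ be the last vertex of $X\cup Y$ before $a$ on $P$. Then:*

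* *there is a path $P^a\in\mathcal F$ that starts at $z$ and agrees with $P$ from $a$ onward;*
* *$z$ is adjacent to no vertex of $J(y)$ that precedes $a$ on $P$;*
* *if $z$ is pure, then $a\in J(z)$.*

Rotating a member of $\mathcal F$ at a vertex of $G_0$ cannot produce a path starting in $X$, by the choice of $P_0$. In particular:

> $(*)$ On a member of $\mathcal F$ starting at $u$, every $b\in J(u)$ is immediately followed by $x_b$.

The vertices of $P$ after $z$, up to and including $a$, lie in the component of $G_0$ containing $a$. We may therefore rotate at the successor of $z$ on $P$; call the result $P^a$. By the observation above, $z\in Y$, so $P^a\in\mathcal F$. Since $z$ has a neighbour in the component of $a$, the last assertion follows.

Suppose $b\in J(y)$ precedes $a$ on $P$. By $(*)$, both $b$ and $x_b$ precede $z$. Thus $x_b$ comes before $b$ on $P^a$. Applying $(*)$ to $P^a$ gives $b\notin J(z)$.

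**(iv)** *Let $P\in\mathcal F$ start at a pure vertex $y$. Let $b$ be the last vertex of $J(y)$ on $P$, and let $z$ be the first vertex of $P^b$. Then $|I_0\setminus(J(y)\cup J(z))|\le q$.*

If $z$ is not pure, use (i). If $z$ is pure, then (iii) gives $J(y)\cap J(z)=\{b\}$. Both sets have at least two elements, so they cross, and (ii) applies.

**A long chain of neighbourhoods.** We can choose $P\in\mathcal F$, with first vertex $y$, so that
$$
K=\{a\in I_0:\ y\text{ is complete to the component of }G_0\text{ containing }a\}
$$
has size
$$
d\ge\frac{|I_0|-q}{2}\ge(q+2)^2.
$$
This follows from (i) if some member of $\mathcal F$ starts at a vertex that is not pure, and from (iv) otherwise.

List $K$ as $a_1,\dots,a_d$ in order along $P$. For $q+2\le i\le d$, let $y_i$ be the first vertex of $P^{a_i}$, and put $J_i=J(y_i)$. Below, $y_i$ and $J_i$ are used only for indices in this range.

By (iii), $J_i$ contains none of $a_1,\dots,a_{i-1}$. Hence $y_i$ is pure by (i), and so $a_i\in J_i$. By (ii), no two of the sets $J_i$ cross. Since $a_i\in J_i\setminus J_j$ for $i<j$, we obtain
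$$
i<j\ \text{ and }\ J_i\cap J_j\ne\emptyset\quad\Longrightarrow\quad J_j\subseteq J_i.\tag{5}
$$

Put $U=I_0\setminus K$. Every $J_i$ meets $U$, by downward induction on $i$. Indeed, $J_i$ has an element other than $a_i$. If this element is not in $U$, it is some $a_j$ with $j>i$, and then $J_j\subseteq J_i$ by (5).

Moreover, $|U\setminus J_i|\le q$. If $y$ is not pure, then $|U|\le q$ by (i). If $y$ is pure, then $K=J(y)$ crosses $J_i$, and (ii) applies.

Fix a subset of $U$ of size $\min\{|U|,q+1\}$. By the last two paragraphs, every $J_i$ meets this subset. There are $d-q-1>(q+1)(q+2)$ indices, so some vertex lies in $J_i$ for at least $q+3$ indices $i_1<\dots<i_{q+3}$. By (5),
$$
J_{i_1}\supseteq J_{i_2}\supseteq\dots\supseteq J_{i_{q+3}}.
$$

**The contradiction.** Put $i=i_1$ and $j=i_{q+2}$. The paths $P^{a_i}$ and $P^{a_j}$ both agree with $P$ from $a_j$ onward.

Let $b$ be the last vertex of $J_j$ on $P^{a_j}$. Since $a_{i_{q+3}}\in J_j$, the vertex $b$ comes after $a_j$, and hence after $x_{a_j}\in X$. So the last vertex $z$ of $X\cup Y$ before $b$ is the same on $P^{a_i}$ and on $P^{a_j}$.

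The $q+1$ vertices $a_{i_1},\dots,a_{i_{q+1}}$ belong to $J_i$ and precede $b$ on $P^{a_i}$. Since $b\in J_i$ and $y_i$ is pure, (iii) applied to $P^{a_i}$ shows that none of them lies in $J(z)$. None of them lies in $J_j$ either, because their indices are smaller than $j$. Therefore
$$
|I_0\setminus(J_j\cup J(z))|\ge q+1.
$$
This contradicts (iv) applied to $P^{a_j}$. ∎
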